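\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\def\bR{{\mathbb R}}
\def\sE{{\mathscr E}}
\def\sF{{\mathscr F}}
\def\sV{{\mathscr V}}
\def\fm{\mathfrak{m}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Diffusions on lines and surfaces]{Spectral characterization of diffusions on lines and surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Dirichlet form does not remember the topology of its state space, so it is not evident when a symmetric diffusion is one- or two-dimensional. We show that this is decided by the Schr\"odinger operators $-L+V$, where $L$ is the generator and $V$ is bounded. Let $\mu$ be the supremum of the multiplicities of their second eigenvalues. For an irreducible strongly local Dirichlet form with compact resolvent, $\mu=1$ if and only if the diffusion can be realized on the line. If there are no local cut points, for instance if points are polar, then $\mu=3$ if and only if it can be realized in the sphere, and $\mu<\infty$ if and only if it can be realized in a closed surface. The classical multiplicity bounds of Sturm and Cheng thus have converses. The proof rests on a Kuratowski theorem for diffusions without local cut points: either every finite graph is a minor of the form, or the form lives on a closed surface that is determined by its minors.
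\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The surfaces in the title are not given in advance. We start from a symmetric diffusion on an arbitrary state space, possibly fractal or infinite-dimensional, and produce a surface from its Dirichlet form. The underlying question comes from Fukushima's theory of regular representations \cite{F71}. A Dirichlet form can be realized on many different spaces, and one would like to find the simplest. Li \cite{L23} did this for the forms built from a possibly discontinuous scale function and a speed measure, and showed that they are represented by quasidiffusions on the line. There the one-dimensional structure is part of the data. Here we ask how such a structure, and its two-dimensional analogue, can be recognized from the form alone. For the theory of Dirichlet forms we follow \cite{FOT11,CF12}.

When is a diffusion two-dimensional? The dimension of the state space is no guide: \S\ref{SEC53} exhibits a regular Dirichlet form with full support on the $3$-torus which is a planar diffusion in disguise. We say that a form \emph{lives on} a space $S$ if it is quasi-homeomorphic to a form on a subset of $S$. In other words, after an injective change of coordinates the diffusion is a continuous strong Markov process in $S$. Diffusions on the line are described by scale and speed \cite{IM74}. Those in the sphere are far more varied, and include Brownian motion on the Sierpi\'nski carpet.

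Two classical theories suggest an answer. The first is spectral. Sturm--Liouville eigenvalues are simple. On a smooth closed surface the multiplicity of the second eigenvalue is bounded in terms of the topology, and the bound is $3$ for the sphere. This is due to Cheng \cite{C76}, with improvements and extensions to Schr\"odinger operators in \cite{B80,N87,S02} and to rough potentials in \cite{K14}. Colin de Verdi\`ere \cite{CdV86} showed that there is no such bound on manifolds of dimension at least three. He also turned these ideas into a planarity criterion for finite graphs \cite{CdV90}; see \cite{BK26} for metric graphs. The second theory is topological. Kuratowski's theorem was extended to locally connected continua by Claytor \cite{C34}, and Thomassen \cite{T05} determined when such a continuum without local cut points embeds in a surface. Both theories begin with a manifold, a graph or a continuum. A Dirichlet form supplies none of these, since its natural topology is defined only up to polar sets and is in general not metrizable.

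Let $L$ be the generator of an irreducible strongly local Dirichlet form $(\sE,\sF)$ with compact resolvent, and put
\begin{equation}\label{eq:mu}
\mu(\sE):=\sup_{V\in L^\infty}\big\{\text{multiplicity of the second eigenvalue of }-L+V\big\}.
\end{equation}
No topology enters this definition. Our main result, Theorem~\ref{THM45}, states that
\[
\begin{aligned}
\mu(\sE)=1\quad&\Longleftrightarrow\quad \sE\text{ lives on the line},\\
\mu(\sE)=3\quad&\Longleftrightarrow\quad \sE\text{ lives on the sphere},\\
\mu(\sE)<\infty\quad&\Longleftrightarrow\quad \sE\text{ lives on a closed surface}.
\end{aligned}
\]
The last two equivalences assume that there are no local cut points, which is automatic when points are polar. This assumption cannot be dropped (\S\ref{SEC51}). The implications from right to left extend the bounds of Sturm and Cheng to diffusions with no regularity. The implications from left to right are the main point, and we know of no earlier result of this kind for diffusions.

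The link between spectrum and surface is a notion of \emph{graph minor} for Dirichlet forms. Theorem~\ref{THM34} shows that a form without local cut points either has every finite graph as a minor, or lives on a closed surface $S$ and has as minors exactly the graphs that embed in $S$. In particular it lives on the sphere if and only if $K_5$ is not a minor. This theorem also holds for any form with a heat kernel, whether or not the spectrum is discrete.

Several ideas are borrowed. Thomassen's theorem is used as a black box. Local connectedness of the fine topology goes back to Fuglede \cite{Fu71}. Our lower bounds adapt the stability argument of \cite{CdV86}. Our upper bounds use the device of finding a complete bipartite minor between nodal domains, as in van der Holst \cite{vdH95}, and a Borsuk--Ulam argument stratified by homology, as in S\'evennec \cite{S02}; see also \cite{LS98}. We do not treat forms with jumps, and the representation we construct is quasi-regular: we do not claim that it is regular on a closed subset of the surface.

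In \S\ref{SEC2} we define domains and minors. The surface is constructed in \S\ref{SEC3}, the spectral characterization is proved in \S\ref{SEC4}, and \S\ref{SEC5} gives examples. The purely topological arguments are placed in two appendices.

\subsection*{Notations}
A \emph{continuum} is a non-empty compact connected metric space. A \emph{closed surface} is a compact connected $2$-manifold without boundary, and $\chi$ is its Euler characteristic. Graphs are finite and simple unless stated otherwise. A space \emph{contains} a graph if the graph embeds in it topologically. We write $\sE(f)=\sE(f,f)$, and $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(E,\fm)$. \emph{Polar} means of zero capacity, and q.e.\ means outside a polar set.

\section{Domains and minors of a Dirichlet form}\label{SEC2}

\subsection{Domains}

Throughout, $(\sE,\sF)$ is an irreducible, strongly local, regular Dirichlet form on $L^2(E,\fm)$. Here $E$ is a locally compact separable metric space with more than one point and $\fm$ is a fully supported Radon measure. The generator is $L$, and the associated diffusion is $X$, with lifetime $\zeta$. Elements of $\sF$ are taken quasi-continuous, and $\sF_A:=\{f\in\sF:f=0\text{ q.e. off }A\}$. A \emph{nest} is an increasing sequence of compact sets $F_k$ such that $\bigcup_k\sF_{F_k}$ is dense in $\sF$. We use the following facts from \cite{FOT11,CF12}.
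\begin{itemize}
\item[(F1)] Given a polar set and countably many quasi-open sets and quasi-continuous functions, any nest can be shrunk to one that misses the polar set and on whose members the sets are relatively open and the functions are continuous.
\item[(F2)] An $\fm$-negligible quasi-open set is polar. Up to polar sets, the quasi-open sets are the sets $\{u>0\}$ with $u\in\sF$ and $0\le u\le1$.
\item[(F3)] For any nest, $\mathbf P_\fm$-a.s., the path of $X$ on each $[0,t]$ with $t<\zeta$ is continuous and stays in some $F_k$.
\item[(F4)] For quasi-open $U$, the \emph{part} $(\sE,\sF_U)$ is the Dirichlet form of $X$ killed on leaving $U$.
\item[(F5)] The energy measures $\Gamma(f,g)$, normalized by $\Gamma(f,g)(E)=\sE(f,g)$, charge no polar set and obey the chain and Leibniz rules. Moreover $\Gamma(f):=\Gamma(f,f)$ vanishes on each level set of $f$.
\end{itemize}

A \emph{splitting} of a quasi-open set $U$ is a pair of disjoint quasi-open sets $A,A'$ whose union is $U$ q.e. By (F1) and (F3), $X$ cannot pass from $A$ to $A'$ without leaving $U$. So $A$ is invariant for the part on $U$. By \cite[Theorem~1.6.1]{FOT11}, $f1_A\in\sF_A$ for $f\in\sF_U$, and $\sF_A$ is $\sE$-orthogonal to $\sF_{A'}$. Conversely, if $A$ is invariant and $U=\{u>0\}$, then $u1_A$ and $u-u1_A$ belong to $\sF$, and the positivity sets of their quasi-continuous versions split $U$.

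\begin{definition}
A \emph{domain} is a non-polar quasi-open set with no splitting into two non-polar sets. Equivalently, the part on it is irreducible.
\end{definition}

In particular $E$ is a domain. Two hypotheses will appear.

\begin{hypothesis}\leavevmode
\begin{itemize}
\item[(LC)] Every non-polar quasi-open set is q.e.\ a countable disjoint union of domains, called its \emph{components}.
\item[(NC)] There are no local cut points: $U\setminus\{x\}$ is a domain for every domain $U$ and every $x\in E$.
\end{itemize}
\end{hypothesis}

Clearly (NC) holds when all points are polar. The first hypothesis is mild.

\begin{lemma}\label{LM23}
If the resolvent is compact, or has a density with respect to $\fm$, then {\rm(LC)} holds.
\end{lemma}
\begin{proof}
The $1$-resolvent $G$ of the part on $U=\{u>0\}$ inherits either property, and it is injective. Suppose that the $\sigma$-algebra of invariant sets has an atomless piece $A$ of positive measure. Partition $A$ into invariant sets $A_i$ that are arbitrarily small for a fixed finite measure equivalent to $\fm$. If $G$ is compact, an eigenfunction $f\in L^2(A)$ breaks into arbitrarily many non-zero eigenfunctions $f1_{A_i}$ with the same eigenvalue, which is impossible. If $G$ has a density, it vanishes on $A\times A$ off $\bigcup_iA_i\times A_i$. It then vanishes a.e.\ on $A\times A$, which is also impossible. Hence $U$ is a.e.\ a countable union of atoms $A_i$. The orthogonal series $u=\sum_iu1_{A_i}$ converges in $\sF$, and the positivity sets of its terms are the required domains.
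\end{proof}

A domain need not be a connected set, but it is exhausted by continua.

\begin{lemma}\label{LM24}
Assume {\rm(LC)}. Let $\{F_k\}$ be a nest, let $u\in\sF$ be continuous on each $F_k$, and suppose that $U=\{u>0\}$ is a domain. Then there are increasing domains $W_j$ with union $U$ q.e., and increasing continua $C_j$, such that $W_j\subset C_j$ q.e.\ and each $C_j$ lies in $U\cap F_k$ for some $k$.
\end{lemma}
\begin{proof}
Take a sequence $g_i\in\bigcup_k\sF_{F_k}$ that is dense in $\sF$. The quasi-open sets
\[
O_j:=\{u>1/j\}\cap\bigcup_{i\le j}\{g_i\ne0\}
\]
increase to $U$ q.e. Each lies q.e.\ in a compact set $F_k\cap\{u\ge1/j\}$. We may discard those that are polar. Fix a component of the first one, and let $W_j$ be the component of $O_j$ containing it. Every component of every $O_j$ is q.e.\ contained in $\bigcup_jW_j$ or disjoint from it. Since $U$ is a domain, $\bigcup_jW_j=U$ q.e.

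Let $C_j$ be the support of $\fm|_{W_j}$. It lies in the compact set above, and $W_j\setminus C_j$ is polar by (F2). It is connected, since disjoint open neighbourhoods of two complementary closed pieces would split $W_j$.
\end{proof}

\subsection{Minors and representations}

Let $H$ be a graph. A family of sets indexed by the vertices and edges of $H$ \emph{has the pattern of} $H$ if two distinct members meet exactly when they are indexed by an edge and one of its ends. For quasi-open sets, to meet means to have a non-polar intersection.

\begin{definition}\leavevmode
\begin{itemize}
\item[(1)] $H$ is a \emph{minor} of $\sE$ if some family of domains has the pattern of $H$.
\item[(2)] $\sE$ \emph{lives on} a metric space $S$ if there are a nest $\{F_k\}$ and an injection $\varphi:\bigcup_kF_k\to S$ that is continuous on each $F_k$.
\end{itemize}
\end{definition}

\begin{remark}
In (2), $\varphi$ is a quasi-homeomorphism onto a $\sigma$-compact subset of $S$. After removing an exceptional set, $\varphi(X)$ is therefore a continuous strong Markov process in $S$ whose Dirichlet form is equivalent to $(\sE,\sF)$. All the notions above are invariant under quasi-homeomorphisms. So they do not depend on the regular representation chosen, and our results apply to quasi-regular forms as well; see \cite[\S1.4]{CF12} and \cite[\S A.4]{FOT11}.
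\end{remark}

\begin{lemma}\label{LM27}
If a family of continua in a closed surface $S$ has the pattern of $H$, then $S$ contains $H$.
\end{lemma}
\begin{proof}
Thicken the continua to connected open sets $O_\alpha$ with the same pattern. For each vertex $v$ choose a polygonal tree $T_v\subset O_v$ that meets $O_e$ for every edge $e$ at $v$. For $e=vw$ choose a polygonal arc in $O_e$ that joins $T_v$ to $T_w$ and meets them only at its ends. Contracting the trees gives an embedding of $H$.
\end{proof}

\begin{corollary}\label{COR28}
Assume {\rm(LC)}, and let $H$ be a minor of $\sE$. Then there are domains $W_\alpha$ and continua $C_\alpha\supset W_\alpha$ such that both families have the pattern of $H$. The continua can be taken inside a member of any given nest. In particular, if $\sE$ lives on a closed surface $S$, then $S$ contains $H$.
\end{corollary}
\begin{proof}
Write the domains of the minor as $\{u_\alpha>0\}$ with $u_\alpha\ge0$. Shrink the nest so that on it the $u_\alpha$ are continuous, and $u_\alpha u_\beta=0$ whenever the corresponding domains do not meet. Apply Lemma~\ref{LM24} with $j$ large and delete a polar set from each $W_\alpha$. For the last assertion apply Lemma~\ref{LM27} to the continua $\varphi(C_\alpha)$.
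\end{proof}

\section{Representations on lines and surfaces}\label{SEC3}

\subsection{Completion of the state space}

We first replace $E$ by a space whose connected open sets are domains.

\begin{proposition}\label{PRO31}
Assume {\rm(LC)}. Then $\sE$ lives on a connected, locally connected, complete metric space $M$ such that every graph contained in $M$ is a minor of $\sE$. If {\rm(NC)} holds, then moreover
\begin{equation}\label{eq:nc}
O\setminus\{z\}\text{ is connected for every connected open }O\subset M\text{ and every }z\in M.
\end{equation}
\end{proposition}
\begin{proof}
Fix a bounded metric $\rho$ on $E$ and a countable base $\mathscr B\ni E$ closed under finite intersections. Let $\mathscr D$ be the countable family of all components of members of $\mathscr B$. Delete a polar set from $E$ so that, on the remainder $E_0$, the components of each $G\in\mathscr B$ partition $G\cap E_0$, and every q.e.\ inclusion between members of $\mathscr D$ is an exact inclusion. From now on we intersect these sets with $E_0$.

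Suppose that $x\in D\cap D'$, where $D,D'$ are components of $G,G'$. The component of $G\cap G'$ containing $x$ lies in a single component of $G$ and of $G'$, hence in $D\cap D'$. So $\mathscr D$ is a base of a topology $\tau$ on $E_0$, finer than the original one. Non-empty $\tau$-open sets are quasi-open and non-polar.

A non-empty $\tau$-open set is $\tau$-connected if and only if it is a domain. One direction is clear. For the other, take a splitting of the set. Each $D\in\mathscr D$ inside the set lies q.e.\ in one of the two pieces. Two such $D$ that intersect have a non-polar intersection, so they lie in the same piece. This divides the set into two disjoint $\tau$-open parts.

In particular $(E_0,\tau)$ is connected and locally connected. Put
\[
d(x,y):=\inf\{\operatorname{diam}_\rho O:\ O\text{ is $\tau$-open and $\tau$-connected},\ x,y\in O\}.
\]
This is a metric, and it induces $\tau$. Indeed, components of small members of $\mathscr B$ have small $d$-diameter. Conversely, if $x$ lies in the component $D$ of $G$ and $d(x,y)<\rho(x,E\setminus G)$, then $y\in D$. The definition of $d$ also gives:
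\begin{equation}\label{eq:ulc}
\text{if }d(x,y)<r,\text{ then }x,y\text{ lie in a connected open set of $d$-diameter less than }r.
\end{equation}

Let $M$ be the completion of $(E_0,d)$. It is connected. By (F1) there is a nest in $E_0$ on whose members every $D\in\mathscr D$ is relatively open, so $\sE$ lives on $M$. For $z\in M$, \eqref{eq:ulc} shows that $B(z,r)\cap E_0$ lies in a connected subset of $B(z,3r)$. The closure of that subset is a connected neighbourhood of $z$. Hence $M$ is locally connected.

Let $O\subset M$ be non-empty, open and connected. We claim that $O\cap E_0$ is connected, and thus a domain. Otherwise it divides into two non-empty open parts, whose closures share a point of $O$. Applying \eqref{eq:ulc} to points of the two parts near that point gives a contradiction.

If $M$ contains $H$, then the closed thirds of the edges give continua with the pattern of $H$. Thicken them to connected open sets with the same pattern. Their traces on $E_0$ show that $H$ is a minor. Finally, under (NC) the $\tau$-open set $(O\cap E_0)\setminus\{z\}$ is a domain. It is therefore connected, and it is dense in $O\setminus\{z\}$. This proves \eqref{eq:nc}.
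\end{proof}

The space $M$ has more than one point, and its connected open subsets are arcwise connected \cite[\S50.II]{Ku68}. In general it is not locally compact, so we shall exhaust the nest by continua in $M$.

\subsection{Excluded minors}

\begin{theorem}\label{THM32}
Assume {\rm(LC)}. Then $\sE$ lives on $\bR$ if and only if neither $K_3$ nor $K_{1,3}$ is a minor of $\sE$.
\end{theorem}
\begin{proof}
No family of intervals has the pattern of $K_3$ or $K_{1,3}$, so necessity follows from Corollary~\ref{COR28}. Conversely, suppose that these minors are excluded. Then $M$ contains no simple closed curve and no triod. Every compact subset of $M$ lies in a locally connected continuum: write it as a continuous image of the Cantor set, and fill the gaps with arcs whose diameters tend to zero. A non-degenerate locally connected continuum without simple closed curves and triods is an arc \cite[Chapter~8]{Na92}. So the members of the nest lie in an increasing sequence of arcs. Embed these in $\bR$ one after another, each embedding extending the previous one.
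\end{proof}

A continuum is \emph{locally $2$-connected} if every point $z$ has arbitrarily small open neighbourhoods $O$ such that $O$ and $O\setminus\{z\}$ are connected. We use the following result for non-degenerate continua.

\begin{theorem}[Thomassen \cite{T05}]\label{THM33}
Let $Y$ be a locally $2$-connected continuum. Either $Y$ contains an infinite complete graph, and hence every finite graph, or there is a unique closed surface $S$ such that $Y$ and $S$ contain the same finite graphs. In the second case $Y$ embeds in $S$.
\end{theorem}

We can now prove the Kuratowski theorem for diffusions.

\begin{theorem}\label{THM34}
Assume {\rm(LC)} and {\rm(NC)}. Exactly one of the following holds.
\begin{itemize}
\item[\rm(1)] Every graph is a minor of $\sE$, and $\sE$ lives on no closed surface.
\item[\rm(2)] There is a unique closed surface $S(\sE)$ whose graphs are exactly the minors of $\sE$, and $\sE$ lives on $S(\sE)$.
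\end{itemize}
Furthermore, $\sE$ lives on the sphere if and only if $K_5$ is not a minor, and if and only if $K_6$ is not a minor.
\end{theorem}
\begin{proof}
No closed surface contains every graph. So if every graph is a minor, Corollary~\ref{COR28} gives (1).

Suppose that some graph $H$ is not a minor. Regard the nest of Proposition~\ref{PRO31} as a sequence of compact sets $F_n\subset M$. By Proposition~\ref{PROA1} there are locally $2$-connected continua $Y_1\subset Y_2\subset\cdots\subset M$ with $F_n\subset Y_n$. None of them contains $H$. Theorem~\ref{THM33} attaches to each $Y_n$ a closed surface that does not contain $H$. There are only finitely many such surfaces, so after passing to a subsequence all of them equal one surface $S$.

Choose an embedding $\varphi_1:Y_1\to S$. Given $\varphi_n$, take any embedding $\psi:Y_{n+1}\to S$. By Proposition~\ref{PROA2} there is a homeomorphism $h$ of $S$ with $h\circ\psi=\varphi_n$ on $Y_n$. Put $\varphi_{n+1}:=h\circ\psi$. These maps combine to an injection $\bigcup_nY_n\to S$ that is continuous on each $F_n$. Thus $\sE$ lives on $S$.

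Every minor of $\sE$ embeds in $S$ by Corollary~\ref{COR28}. Every graph in $S$ is contained in $Y_1$, so it is a minor. Uniqueness of $S$ follows from Theorem~\ref{THM33} applied to $S$ itself. For the last assertion, the sphere contains neither $K_5$ nor $K_6$, while every other closed surface contains $K_6$.
\end{proof}

\section{Multiplicities of Schr\"odinger operators}\label{SEC4}

In this section the resolvent is compact. Equivalently, $\sF$ embeds compactly in $L^2(E,\fm)$. Thus (LC) holds, and $\mu(\sE)$ is defined by \eqref{eq:mu} with $V$ ranging over the real functions in $L^\infty(E,\fm)$. By irreducibility, the first eigenvalue of $-L+V$ is simple and has an a.e.\ positive eigenfunction.

\subsection{Minors create multiplicity}

The next lemma takes the place of a Poincar\'e inequality.

\begin{lemma}\label{LM41}
Let $U$ be a domain. If $f_k\in\sF$, $\Gamma(f_k)(U)\to0$ and $f_k\to f$ a.e.\ on $U$, then $f$ is a.e.\ constant on $U$.
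\end{lemma}
\begin{proof}
Write $U=\{u>0\}$ as in (F2). For a smooth $\Phi:\bR\to[0,1]$ with bounded derivative,
\[
\sE(u\Phi(f_k))^{1/2}\le\|\Phi'\|_\infty\Gamma(f_k)(U)^{1/2}+\sE(u)^{1/2}.
\]
Hence $u\Phi(f)\in\sF$, with energy at most $\sE(u)$. Letting $\Phi$ tend pointwise to $1_{(c,\infty)}$ gives $u1_{\{f>c\}}\in\sF$. The positivity sets of this function and of $u-u1_{\{f>c\}}$ split $U$. So one of the two functions vanishes, for every $c$.
\end{proof}

\begin{proposition}\label{PRO42}
If $K_n$ is a minor of $\sE$, then $\mu(\sE)\ge n-1$. If $K_{1,3}$ is a minor, then $\mu(\sE)\ge2$.
\end{proposition}
\begin{proof}
Let $H$ be the graph in question and $n\ge2$ its number of vertices. We approximate the Laplacian of $H$ by weighted versions of $\sE$, keep its multiple eigenvalue by a degree argument, and finally convert the weights into a potential.

\emph{Step 1: a stable multiple eigenvalue.} For positive edge weights $s=(s_e)$ consider the quadratic form
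\[
\Lambda_s(x):=\sum_{e=vw}s_e(x_v-x_w)^2,\qquad x\in\bR^n,
\]
which we identify with its matrix. Let $\lambda>0$ be the second eigenvalue of $\Lambda_{\mathbf 1}$. Let $Z$ be its eigenspace, $r=\dim Z$, and $P$ the orthogonal projection onto $Z$. For $K_n$, $Z$ consists of the vectors with sum zero, and $r=n-1$. For $K_{1,3}$, it consists of those that also vanish at the centre, and $r=2$. In both cases the forms $(x_v-x_w)^2$, with $vw$ an edge, span all quadratic forms on $Z$.

Given numbers $\lambda_0\le\lambda_1\le\cdots$ and vectors $x^j\in\bR^n$, set
\[
\Psi:=\sum_{j=1}^r(\lambda_j-\lambda)\,Px^j\otimes Px^j,\qquad
\Theta:=\sum_{j=1}^rPx^j\otimes Px^j .
\]
If $\Theta$ is invertible on $Z$ and $\Psi=0$, then $\lambda_1=\dots=\lambda_r=\lambda$.

Apply this to the eigenvalues and orthonormal eigenvectors of $\Lambda_s$, with $\lambda_n:=\infty$. For $s$ near $\mathbf 1$ we get $\Psi_0(s)=P(\Lambda_s-\lambda)\Pi_sP$, where $\Pi_s$ is the spectral projection for $\lambda_1,\dots,\lambda_r$. This map is smooth and vanishes at $\mathbf 1$. Its differential there is $t\mapsto P\Lambda_tP$, which is onto. By Brouwer's theorem, for every small closed ball $B$ around $\mathbf 1$ there is $\eta>0$ such that each continuous map that is $\eta$-close to $\Psi_0$ on $B$ has a zero in $B$.

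Call a family of data indexed by $s\in B$ \emph{good} if, on $B$,
\[
\lambda_0<\lambda_1,\qquad\lambda_r<\lambda_{r+1},\qquad\Theta\text{ is invertible},\qquad\|\Psi-\Psi_0\|<\eta,
\]
and the $\lambda_j$, $\Psi$ and $\Theta$ are continuous. Fix $B$ so small that the family $\Lambda_s$ is good. Goodness passes to continuous families that approximate a good family uniformly. Every good family has a member with
\begin{equation}\label{eq:mult}
\lambda_0<\lambda=\lambda_1=\dots=\lambda_r<\lambda_{r+1}.
\end{equation}

\emph{Step 2: weighted forms.} Take $W_\alpha\subset C_\alpha$ from Corollary~\ref{COR28}. Let $W$ be the union of the vertex domains $W_v$, and let $Jf\in\bR^n$ be the vector of $\fm$-averages of $f$ over them. For Borel functions $a,b$ bounded above and away from zero, the form
\[
\sE^a(f):=\int a\,d\Gamma(f),\qquad f\in\sF,
\]
on $L^2(E,b\fm)$ has eigenvalues $\lambda_0\le\lambda_1\le\cdots$ and orthonormal eigenfunctions $f_j$. We attach to $(a,b)$ the data $(\lambda_j,Jf_j)$.

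Let $b$ be fixed and $a_k\to a$ q.e.\ with uniform bounds. If $u_k,u$ are the images of one function under the corresponding $1$-resolvents, then
\[
\sE^{a_k}(u_k-u)+\int(u_k-u)^2b\,d\fm=\int(a-a_k)\,d\Gamma(u,u_k-u).
\]
By the Cauchy--Schwarz inequality and dominated convergence, $u_k\to u$. The resolvents are self-adjoint and map the unit ball into a fixed compact set, so they converge in norm. Hence the $\lambda_j$ converge, and so do $\Psi$ and $\Theta$ whenever $\lambda_0<\lambda_1$ and $\lambda_r<\lambda_{r+1}$ in the limit.

We also need
\begin{equation}\label{eq:coer}
\|f\|^2\le C\Big(\sE(f)+\int_Wf^2d\fm\Big),\qquad f\in\sF.
\end{equation}
If this failed, compactness and Lemma~\ref{LM41} would give a non-zero constant function vanishing on $W$.

\emph{Step 3: the edges.} For $e=vw$ put
\[
c_e:=\inf\{\Gamma(f)(W_e):f\in\sF,\ 0\le f\le1,\ f=1\text{ on }W_v,\ f=0\text{ on }W_w\}.
\]
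This is finite by regularity. Suppose that $c_e=0$, take a minimizing sequence $f_k$, and write $W_e=\{u>0\}$. Then $uf_k$ is bounded in $\sF$, so a subsequence of $f_k$ converges a.e.\ on $W_e$. The limit is constant by Lemma~\ref{LM41}, although $W_e$ meets both $W_v$ and $W_w$. Hence $c_e>0$.

Define
\[
a_{\varepsilon,R,s}:=\begin{cases}R&\text{on }W,\\ s_e/c_e&\text{on }W_e\setminus W,\\ \varepsilon&\text{elsewhere},\end{cases}
\qquad
b_R:=\begin{cases}1/\fm(W_v)&\text{on }W_v,\\ 1/R&\text{off }W.\end{cases}
\]
Let $\Lambda^\varepsilon_s(x)$ be the minimum of $\sE^{a_{\varepsilon,R,s}}(f)$ over those $f\in\sF$ that equal $x_v$ q.e.\ on each $W_v$. Such $f$ have $\Gamma(f)(W)=0$, so $R$ plays no role. By \eqref{eq:coer} the minimizer exists and is linear in $x$, so $\Lambda_s^\varepsilon$ is a quadratic form. It is continuous in $s$.

Rescale and truncate such an $f$, and multiply it by a cut-off function equal to $1$ on all the $C_\alpha$. This gives $\Gamma(f)(W_e)\ge c_e(x_v-x_w)^2$, and therefore $\Lambda^\varepsilon_s\ge\Lambda_s$.

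For an upper bound, let $f_e$ attain $c_e$ up to a factor $1+\delta$. By regularity choose bounded $\psi_v,\xi_e\in\sF$ such that $\psi_v=1$ on $C_v$, $\psi_v=0$ on the other vertex continua, $\xi_e=1$ on $C_e$, and $\xi_e=0$ on every $C_\alpha$ disjoint from $C_e$. With $\psi:=\sum_vx_v\psi_v$, the function
\[
f:=\psi+\sum_{e=vw}\xi_e\big(x_w+(x_v-x_w)f_e-\psi\big)
\]
equals $x_v$ on $W_v$ and $x_w+(x_v-x_w)f_e$ on $W_e$. Thus
\[
\Lambda^\varepsilon_s(x)\le(1+\delta)\Lambda_s(x)+\varepsilon C_\delta|x|^2 .
\]
So $\Lambda^\varepsilon_s\to\Lambda_s$ uniformly on $B$ as $\varepsilon\to0$. Fix $\varepsilon$, smaller than $1$ and than all $s_e/c_e$ with $s\in B$, such that the family $\Lambda^\varepsilon_s$ is good.

\emph{Step 4: the vertices.} Let $R_k\to\infty$ and $s_k\to s$ in $B$. Let $\lambda_j^k$ be the eigenvalues for $(a_{\varepsilon,R_k,s_k},b_{R_k})$. Using the minimizers of Step~3 in the min-max principle gives
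\begin{equation}\label{eq:limsup}
\limsup_k\lambda^k_j\le\lambda_j(\Lambda^\varepsilon_s),\qquad j<n.
\end{equation}
Consider functions $g_k$ whose norms and energies for these weights are bounded. By \eqref{eq:coer} they are bounded in $\sF$. Along a subsequence they converge to some $g$ weakly in $\sF$, in $L^2(E,\fm)$ and a.e. Since $\Gamma(g_k)(W_v)=O(1/R_k)$, Lemma~\ref{LM41} shows that $g$ is constant on each $W_v$. By weak lower semicontinuity, the lower limit of the energies is at least $\Lambda^\varepsilon_s(Jg)$. For two such sequences, the weighted inner products converge to the Euclidean inner product of the limit vectors.

Apply this to the eigenfunctions. As $\bR^n$ has no $n+1$ orthonormal vectors, $\lambda^k_n\to\infty$. Along a subsequence, the data with $j<n$ converge to numbers $\lambda^\infty_j$ and an orthonormal basis $x^j$. Applying the energy bound to linear combinations gives
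\[
\Lambda^\varepsilon_s\le\sum_{j<n}\lambda_j^\infty\,x^j\otimes x^j .
\]
By \eqref{eq:limsup} the right side has no larger trace, so equality holds. Hence the data of $(a_{\varepsilon,R,s},b_R)$ approximate those of $\Lambda^\varepsilon_s$ uniformly on $B$. Fix $R>1$ such that this family is good.

\emph{Step 5: from weights to a potential.} We have
\[
\sqrt{a_{\varepsilon,R,s}}=\sqrt\varepsilon+\sum_i\beta_i(s)1_{A_i},
\]
where the $\beta_i\ge0$ are continuous and the $A_i$ are the sets $W$ and $W_e\setminus W$. By (F2), each $1_{A_i}$ is a q.e.\ limit of functions $v_k\in\sF$ with $0\le v_k\le1$. Put $\theta_{i,k}:=\alpha_k(\alpha_k-L)^{-1}v_k$, with $\alpha_k$ so large that $\theta_{i,k}-v_k\to0$ q.e. Then $0\le\theta_{i,k}\le1$, and $L\theta_{i,k}$ is bounded. By Step~2, the family
\[
\Big(\big(\sqrt\varepsilon+\textstyle\sum_i\beta_i(s)\theta_{i,k}\big)^2,\ b_R\Big),\qquad s\in B,
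\]
is good for large $k$. Hence \eqref{eq:mult} holds for a pair $(h^2,b_R)$, where $h=\sqrt\varepsilon+\theta$, the function $\theta\ge0$ lies in the domain of $L$, and $\theta$ and $L\theta$ are bounded.

For bounded $f\in\sF$ the Leibniz rule gives $\sE(hf)=\sE^{h^2}(f)-(L\theta,hf^2)$. With the bounded potential $V:=L\theta/h-\lambda b_R/h^2$, this reads
\[
\sE(hf)+\int V(hf)^2d\fm=\sE^{h^2}(f)-\lambda\int f^2b_R\,d\fm .
\]
Multiplication by $h$ is a bijection of the bounded elements of $\sF$, and by this identity it extends to an automorphism of $\sF$. By \eqref{eq:mult}, the form on the right has one negative square and nullity $r$. So $-L+V$ has exactly one negative eigenvalue and an $r$-dimensional kernel.
\end{proof}

\subsection{Surfaces bound multiplicity}

In this subsection we suppose that $\sE$ lives on $S$ through $\varphi$, where
\begin{equation}\label{eq:case}
S=\bR,\qquad\text{or}\qquad S\text{ is a closed surface and (NC) holds.}
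\end{equation}
Fix a bounded $V$. Let $\lambda$ be the second eigenvalue of $-L+V$ and $\sV$ its eigenspace. Unique continuation is not available, so we control the nodal domains by exit distributions.

\begin{lemma}\label{LM43}
For every non-zero $f\in\sV$, the set $\{f>0\}$ is a domain.
\end{lemma}
\begin{proof}
Let $f_0>0$ be a first eigenfunction, and put $Q(g,h):=\sE(g,h)+(Vg,h)$. Since $f\perp f_0$, the function $f$ takes both signs. It is therefore enough to exclude three components $U_1,U_2,U_3$ of $\{f\ne0\}$.

Let $g_i\in\sF_{U_i}$ be the multiple of $|f|1_{U_i}$ with $(g_i,f_0)=1$. By the discussion of splittings, $Q(g_i,h)=\lambda(g_i,h)$ for $h\in\sF_{U_i}$, and $Q(g_i,g_j)=0$ for $i\neq j$. So $g_i-g_j$ is orthogonal to $f_0$ and has Rayleigh quotient $\lambda$. Hence it belongs to $\sV$. Choose $\alpha>0$ with $w:=\lambda+\alpha-V\ge1$, and write $\sE_\alpha=\sE+\alpha(\cdot,\cdot)$. Then the functional
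\[
\ell(h):=\lambda(g_i,h)-Q(g_i,h)=(wg_i,h)-\sE_\alpha(g_i,h),\qquad h\in\sF,
\]
does not depend on $i$, and it vanishes on each $\sF_{U_i}$.

Shrink the nest of $\varphi$ so that on it the $g_i$ are continuous and $g_ig_j=0$ for $i\ne j$. Take $U_i=\{g_i>0\}\cap\bigcup_kF_k$, and let $\tau_i$ be the exit time of $U_i$. By \cite[Theorem~4.3.1]{FOT11}, the function
\[
\mathbf H_ih(x):=\mathbf E_x\big[e^{-\alpha\tau_i}h(X_{\tau_i});\tau_i<\zeta\big]
\]
is $\sE_\alpha$-orthogonal to $\sF_{U_i}$, and $h-\mathbf H_ih\in\sF_{U_i}$. Thus $\ell(h)=\ell(\mathbf H_ih)=(wg_i,\mathbf H_ih)$. By regularity, the Radon measure
\[
\nu(A):=\mathbf E_{wg_i\fm}\big[e^{-\alpha\tau_i};\ \tau_i<\zeta,\ X_{\tau_i}\in A\big]
\]
does not depend on $i$. By (F3) it charges none of the $U_i$.

We have $\nu\ne0$, since otherwise $U_1$ would be invariant. Under (NC), $\nu$ is not carried by a finite set. Indeed, if it were carried by a finite set $N$ of atoms, then $U_1$ would be invariant for the part on $E\setminus N$. But $E\setminus N$ is a domain containing $U_1$ and $U_2$.

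Let $C_{i,j}$ be the continua of Lemma~\ref{LM24} for $U_i$. Call $z$ \emph{accessible from} $U_i$ if there is a continuous path $\gamma:[0,1]\to F_k$, for some $k$, with
\[
\gamma(0)\in\bigcup_jC_{i,j},\qquad\gamma([0,1))\subset U_i,\qquad\gamma(1)=z .
\]
These points form an analytic set, which has full $\nu$-measure by (F3). So $\nu$-a.e.\ point lies outside $U_1\cup U_2\cup U_3$ and is accessible from all three sets.

If $S=\bR$, one such point $z$ gives three disjoint intervals $\varphi(\gamma([0,1)))$ that omit $\varphi(z)$ and have it as a limit point. This is impossible.

If $S$ is a closed surface, take $p$ such points $z_1,\dots,z_p$, with paths $\gamma_{i,q}$ from $U_i$ to $z_q$. Choose $j$ so that $\gamma_{i,q}$ starts in $C_{i,j}$ for all $i,q$. Choose disjoint closed discs $B_q$ centred at $\varphi(z_q)$ that miss the sets $\varphi(C_{i,j})$ and the paths $\varphi\circ\gamma_{i,q'}$ with $q'\ne q$. Stop $\varphi\circ\gamma_{i,q}$ when it first hits $B_q$. For each $i$, the stopped paths and $\varphi(C_{i,j})$ form a continuum in $\varphi(U_i)$. These three continua are disjoint, and each meets every $B_q$ in one boundary point. Together with smaller concentric discs and radial segments, they have the pattern of $K_{3,p}$. By Lemma~\ref{LM27}, $S$ contains $K_{3,p}$. Euler's formula then gives $3p\le2(p+3-\chi(S))$, which fails for large $p$.
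\end{proof}

Put $\kappa(S):=3$ for an orientable closed surface and $\kappa(S):=4$ for a non-orientable one.

\begin{proposition}\label{PRO44}
Assume \eqref{eq:case}. If $S=\bR$, then $\dim\sV=1$. If $S$ is a closed surface, then $\dim\sV\le\kappa(S)(3-\chi(S))$.
\end{proposition}
\begin{proof}
Suppose that $d:=\dim\sV\ge2$, and let $\Sigma$ be the unit sphere of $\sV$. Fix versions of a basis of $\sV$, and shrink the nest so that they are continuous on it. Every continuum below lies in a member of the nest. Positivity on such a continuum is an open condition on $g\in\Sigma$.

By Lemmas~\ref{LM43} and~\ref{LM24} and compactness, there are finitely many closed sets $T_i$ covering $\Sigma$, domains $W_i$, and continua $C_i\supset W_i$, such that every $g\in T_i$ is positive on $C_i$. Put $I(g):=\{i:g\in T_i\}$. Apply Lemma~\ref{LM24} to the domain $\{g>0\}$. For large $j$, the $j$-th domain given there meets every $W_i$ with $i\in I(g)$. Hence there is a continuum $C_g$ on which $g>0$ and which contains all $C_i$ with $i\in I(g)$. The set
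\[
N_g:=\{g'\in\Sigma:\ I(g')\subset I(g),\ g'>0\text{ on }C_g\}
\]
is an open neighbourhood of $g$.

Take a centrally symmetric triangulation of $\Sigma$ so fine that the closed star of each edge lies in some $N_g$. To a vertex $u$ assign $C_i$ for some $i\in I(u)$. To an edge assign $C_g$, where $N_g$ contains its closed star. To a higher simplex assign the union of the sets assigned to its edges. The set assigned to $\sigma$ is a continuum that increases with $\sigma$, and every $g\in\sigma$ is positive on it. Its image $P_\sigma$ under $\varphi$ is thus a continuum in $S$, and
\begin{equation}\label{eq:carrier}
P_{\sigma'}\subset P_\sigma\quad\text{for }\sigma'\subset\sigma,\qquad P_\sigma\cap P_{-\sigma}=\emptyset .
\end{equation}
If $S=\bR$, the statement that $P_\sigma$ lies to the left of $P_{-\sigma}$ has the same truth value for a simplex and for its faces. As $\Sigma$ is connected, it has the same value for $\sigma$ and $-\sigma$, which is absurd. If $S$ is a closed surface, apply Proposition~\ref{PROB1}.
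\end{proof}

\subsection{Spectral characterization}

We now reach the main result.

\begin{theorem}\label{THM45}
Let $(\sE,\sF)$ be an irreducible, strongly local, regular Dirichlet form with compact resolvent.
\begin{itemize}
\item[\rm(1)] $\mu(\sE)=1$ if and only if $\sE$ lives on $\bR$.
\item[\rm(2)] Assume {\rm(NC)}. If $\sE$ lives on the sphere, then $\mu(\sE)=3$. Otherwise $\mu(\sE)\ge5$.
\item[\rm(3)] Assume {\rm(NC)}. Then $\mu(\sE)<\infty$ if and only if $\sE$ lives on a closed surface. In that case, for $S=S(\sE)$,
\[
\max\{n:S\text{ contains }K_n\}-1\le\mu(\sE)\le\kappa(S)(3-\chi(S)).
\]
\end{itemize}
\end{theorem}
\begin{proof}
If $\mu(\sE)=1$, then Proposition~\ref{PRO42} excludes the minors $K_3$ and $K_{1,3}$, so $\sE$ lives on $\bR$ by Theorem~\ref{THM32}. The converse is in Proposition~\ref{PRO44}.

Assume (NC). In case (1) of Theorem~\ref{THM34} every $K_n$ is a minor, so $\mu(\sE)=\infty$. In case (2) the minors are the graphs in $S(\sE)$, and the two bounds follow from Propositions~\ref{PRO42} and~\ref{PRO44}. This proves (3).

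If $\sE$ lives on the sphere, its minors are planar, so $S(\sE)$ is the sphere and both bounds equal $3$. Otherwise $K_6$ is a minor by Theorem~\ref{THM34}, and $\mu(\sE)\ge5$.
\end{proof}

\begin{remark}
The upper bound is sharp for the sphere. For other surfaces we have not tried to optimize it; in the smooth case S\'evennec \cite{S02} obtains $5-\chi(S)$ when $\chi(S)<0$. The lower bound shows that $\mu(\sE)$ in turn controls the genus, since Ringel and Youngs' embeddings of complete graphs \cite{MT01} give $2-\chi(S(\sE))=O(\mu(\sE)^2)$.
\end{remark}

\section{Examples}\label{SEC5}

\subsection{Intervals and stars}\label{SEC51}

Suppose that $\sE$ lives on $\bR$. Lemma~\ref{LM24}, applied to the domain $E$, shows that $\varphi$ maps $E$ onto an interval up to polar sets. No interior point is polar, since its removal would split $E$. So $\varphi(X)$ is an irreducible diffusion on an interval, and it has a scale function and a speed measure \cite{IM74}. By Theorem~\ref{THM45}(1), the existence of scale and speed is therefore equivalent to the simplicity of all second Schr\"odinger eigenvalues.

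Brownian motion on a star with $p\ge3$ equal legs, reflected at the tips, lives on the sphere. Its second eigenvalue has multiplicity $p-1$. Hence (NC) cannot be omitted from Theorem~\ref{THM45}(2). Joining a sequence of such stars with $p\to\infty$ and summable total length gives a planar tree containing every star, so no multiplicity bound depending only on the surface can hold without (NC).

\subsection{Carpet and sponge}

Consider Brownian motion on the standard Sierpi\'nski carpet \cite{BB99}. Its form domain embeds compactly in the continuous functions. So quasi-open sets are open, and domains are the non-empty connected open sets. The carpet is planar and has no local cut points, so $\mu(\sE)=3$. That is, no bounded potential produces a second eigenvalue of multiplicity four, and some bounded potential produces one of multiplicity three.

For Brownian motion on the Menger sponge, the heat kernel estimates of \cite{BB99} show that the resolvent is compact and that connected open sets are domains. The sponge contains every graph, so $\mu(\sE)=\infty$ by Proposition~\ref{PRO42}. The two state spaces both have topological dimension one, but only the first diffusion lives on a surface.

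\subsection{A planar diffusion filling the $3$-torus}\label{SEC53}

Let $1,\alpha,\beta$ be rationally independent. The map
\[
\iota(x_1,x_2):=(x_1,x_2,\alpha x_1+\beta x_2)\bmod\mathbb Z^3
\]
injects $\bR^2$ densely into $\mathbb T^3$. Use it to transport the Ornstein--Uhlenbeck form of $\bR^2$. The characters of $\mathbb T^3$ pull back to exponentials whose frequencies are dense in $\bR^2$, and these span a dense subspace of the Gaussian Sobolev space. So the transported form is regular on $\mathbb T^3$, with full support. It has compact resolvent and polar points. It lives on the sphere through $\iota^{-1}$, and $\mu(\sE)=3$. Brownian motion on the same torus has every graph as a minor, so it has $\mu(\sE)=\infty$.

\appendix

\section{Locally $2$-connected continua}

\subsection{Exhaustion}

\begin{proposition}\label{PROA1}
Let $M$ be a connected, locally connected, complete metric space with more than one point that satisfies \eqref{eq:nc}. Then every compact $K\subset M$ lies in a non-degenerate locally $2$-connected continuum $Y\subset M$.
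\end{proposition}
\begin{proof}
Call a set \emph{$2$-connected} if it is connected, has more than one point, and stays connected when any point is deleted. This property passes to closures, to increasing unions, and to unions of two such sets with at least two common points. Let $O\subset M$ be non-empty, open and connected.

\emph{Step 1.} The set $O$ contains a simple closed curve. To see this, take an arc in $O$ and join its ends by a second arc that avoids an interior point of the first.

Moreover, any two $2$-connected continua $Z,Z'\subset O$ lie in a $2$-connected continuum in $O$. Take an arc in $O$ with one end in $Z$ and the other in $Z'$. For each of its points $z$, there is another such arc in $O\setminus\{z\}$. By compactness, finitely many of these arcs, including the first, have no common point. Their union with $Z\cup Z'$ is $2$-connected.

\emph{Step 2.} Every non-empty compact $A\subset O$ lies in a $2$-connected continuum in $O$. Choose finite covers $\mathscr U_0=\{O\},\mathscr U_1,\mathscr U_2,\dots$ of $A$ by connected open sets meeting $A$. Arrange that the members of $\mathscr U_n$, $n\ge1$, have diameter less than $2^{-n}$, and that each is contained in a member of $\mathscr U_{n-1}$, its parent. Fix a simple closed curve in every member. By Step~1, link it to the curve of its parent by a $2$-connected continuum inside the parent. The union $Z$ of all the links is $2$-connected. Its closure is $Z\cup A$, which is compact and lies in $O$.

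\emph{Step 3.} Let $K_0\supset K$ be a $2$-connected continuum, and $\varepsilon_0:=1$. Given $K_n$ and $\varepsilon_n$, cover $K_n$ by the non-empty relative interiors of finitely many compact sets $A_{n,i}\subset K_n$, each lying in a connected open set of diameter less than $\varepsilon_n$. By Step~2 choose $2$-connected continua $P_{n,i}\supset A_{n,i}$ of diameter less than $\varepsilon_n$. Put $K_{n+1}:=\bigcup_iP_{n,i}$. Choose $\varepsilon_{n+1}\le\varepsilon_n/2$ so that disjoint sets $P_{n,i}$ are more than $6\varepsilon_{n+1}$ apart. The closure $Y$ of $\bigcup_nK_n$ lies within $2\varepsilon_n$ of $K_n$ for every $n$. Since $M$ is complete, $Y$ is a continuum.

Fix $z\in Y$ and $n$, and write $\varepsilon=\varepsilon_{n+1}$. Let $T_0$ be the union of the $P_{n,i}$ that meet $B(z,3\varepsilon)$. These sets intersect pairwise. For $k\ge1$, obtain $T_k$ from $T_{k-1}$ by adding every $P_{n+k,i}$ for which $A_{n+k,i}$ has at least two points in $T_{k-1}$.

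A common point of two of the sets forming $T_0$ lies in the relative interior of some $A_{n+1,j}$. This $A_{n+1,j}$ has infinitely many points in each of the two. It follows that $T_1$ is $2$-connected, and then so is every $T_k$. Let $T$ be the closure of $\bigcup_kT_k$. It is a $2$-connected subset of $Y$, of diameter $O(\varepsilon_n)$.

Put $r_k:=\varepsilon+\sum_{l>n+k}\varepsilon_l$. We claim that $K_{n+k+1}\cap B(z,r_k)\subset T_k$. This holds for $k=0$, because $r_0\le3\varepsilon$. For $k\ge1$, a point of this set lies in some $P_{n+k,i}$. By induction,
\[
A_{n+k,i}\subset K_{n+k}\cap B(z,r_{k-1})\subset T_{k-1},
\]
so $P_{n+k,i}\subset T_k$. This proves the claim, and hence $T\supset Y\cap B(z,\varepsilon)$.

Thus $z$ has arbitrarily small $2$-connected neighbourhoods in $Y$. In particular $Y$ is locally connected. Let $O'$ be a connected open neighbourhood of $z$ in $Y$, and take $T\subset O'$ as above. Every component of $O'\setminus\{z\}$ accumulates at $z$, so it meets the connected set $T\setminus\{z\}$. Therefore $O'\setminus\{z\}$ is connected.
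\end{proof}

\subsection{Uniqueness of the embedding}

For the sphere, results of the following kind are classical; see \cite{RT02} and the references there. We include a proof that covers all closed surfaces.

\begin{proposition}\label{PROA2}
Let $Y$ be a locally $2$-connected continuum that contains every graph contained in the closed surface $S$. Then any two embeddings of $Y$ in $S$ differ by a homeomorphism of $S$.
\end{proposition}
\begin{proof}
Regard $Y$ as a subset of $S$ through any embedding, and call the components of $S\setminus Y$ \emph{faces}.

\emph{The faces are Jordan domains, and only finitely many exceed any given diameter.} The set $Y$ contains a copy of the graph of a simplicial triangulation of $S$. By Euler's formula, this copy also divides $S$ into triangles. Let $\Delta$ be one of the closed triangles. An arc of $Y$ with ends in $\Delta$ can be rerouted along $\partial\Delta$ between its first and last visits to $\partial\Delta$. This shows that $Y\cap\Delta$ is a locally connected continuum without cut points. The complementary domains of such a plane continuum are bounded by simple closed curves and have diameters tending to zero \cite[\S61.II]{Ku68}. By the Schoenflies theorem, the closures of the faces are closed discs.

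\emph{Distinct faces have disjoint closures.} Suppose that $z\in\partial D\cap\partial D'$. An arc through $z$ in $D\cup\{z\}\cup D'$ cuts a small disc around $z$ into two parts. The two branches of $\partial D$ at $z$ lie in different parts, and the arc meets $Y$ only at $z$. This contradicts local $2$-connectedness.

Call a simple closed curve $J\subset Y$ \emph{peripheral} if each $z\in J$ has arbitrarily small neighbourhoods $N$ in $Y$ with $N\setminus J$ connected. This notion does not refer to the embedding.

\emph{Face boundaries are peripheral.} Let $J=\partial D$, and collapse the closure of every other face to a point. By Moore's theorem \cite[\S25]{D86}, the quotient $S'$ is a closed surface. The quotient map $q$ embeds $\overline D$. It maps $Y$ onto $S'\setminus q(D)$ with connected fibres, and the fibres over $q(J)$ are points. Take for $N$ the preimages in $Y$ of small half-discs around $q(z)$. Then $N\setminus J$ is connected, because it is the preimage of a connected set under a closed map with connected fibres.

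\emph{Peripheral curves bound faces.} Let $J$ be peripheral and $z\in J$. Take a disc around $z$ in which $J$ is a diameter, and take $N$ inside this disc. The set $N\setminus J$ lies on one side of the diameter. A small half-disc on the other side therefore misses $Y$ and lies in a face. So a neighbourhood of $z$ in $J$ lies in the boundary of a face. Since the closures of the faces are disjoint and $J$ is connected, this face is the same for all $z$. Its boundary is then $J$.

Now let $\psi_1,\psi_2$ be two embeddings. The map $\psi_2\circ\psi_1^{-1}$ matches the face boundaries of one with those of the other. Extend it over each closed face by coning. The result is a bijection of $S$. It is continuous because the diameters of the faces tend to zero on both sides, and so it is a homeomorphism.
\end{proof}

\section{A Borsuk--Ulam bound}

\begin{proposition}\label{PROB1}
Let continua $P_\sigma$ in a closed surface $S$ be indexed by the simplices of a centrally symmetric triangulation of the $(d-1)$-sphere, and suppose that \eqref{eq:carrier} holds. Then $d\le\kappa(S)(3-\chi(S))$.
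\end{proposition}
\begin{proof}
All coefficients are in $\mathbb Z/2$. Put $b:=2-\chi(S)=\dim H_1(S)$ and $\kappa:=\kappa(S)$. Triangulate $S$ finely, and replace each $P_\sigma$ by the union of the closed triangles that meet it. Then the $P_\sigma$ are connected subcomplexes, and \eqref{eq:carrier} still holds.

Let $\Omega_\sigma$ be the component of $S\setminus P_\sigma$ containing $P_{-\sigma}$, and put $R_\sigma:=S\setminus\Omega_\sigma$. This is a proper connected subcomplex that contains $P_\sigma$ and increases with $\sigma$. It avoids $P_{-\sigma}$, so it lies in $\Omega_{-\sigma}$. Hence $R_\sigma\cap R_{-\sigma}=\emptyset$. If a $1$-cycle in $P_\sigma$ is null-homologous in $S$, it bounds two complementary $2$-chains. Since $\Omega_\sigma$ is connected and misses the cycle, one of these chains is supported in $R_\sigma$.

Let $A_\sigma$ be the image of $H_1(P_\sigma)$ in $H_1(S)$. The spaces $A_\sigma$ and $A_{-\sigma}$ are orthogonal for the non-degenerate intersection form. So
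\[
k(\sigma):=\dim A_\sigma+\dim A_{-\sigma}\in\{0,\dots,b\}.
\]
Let $\Sigma_k$ be the full subcomplex of the barycentric subdivision spanned by the $\sigma$ with $k(\sigma)=k$. It is invariant under the antipodal map. Its simplices are chains $c=(\sigma_0\subset\dots\subset\sigma_j)$, and $A_\sigma$ is constant along each chain.

We construct a chain map $\phi:C_*(\Sigma_k)\to C_*(S)$ such that $\phi(c)$ is supported in $R_{\sigma_j}$. Extend the class map on $1$-cycles to a linear map $\pi:C_1(S)\to H_1(S)$. For each subspace $A\subset H_1(S)$ fix a projection $p_A$ onto $A$.
\begin{itemize}
\item Send a vertex $\sigma$ to a vertex of $P_\sigma$.
\item Send an edge $(\sigma_0\subset\sigma_1)$ to a $1$-chain $\gamma$ in $P_{\sigma_1}$ with the correct boundary. By adding a cycle of $P_{\sigma_1}$, arrange that $p_A\pi(\gamma)=0$ for $A=A_{\sigma_1}$.
\item The boundary of a triangle is then sent to a cycle in $P_{\sigma_2}$. Its class lies in $A=A_{\sigma_2}$ and is killed by $p_A$, so it is zero. Send the triangle to a $2$-chain in $R_{\sigma_2}$ bounded by this cycle.
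\item The boundary of a $3$-simplex is sent to a $2$-cycle in $R_{\sigma_3}\ne S$, which must vanish. Put $\phi=0$ in degrees at least $3$.
\end{itemize}

Let $T\subset S\times S$ be the cell complex of products of disjoint closed simplices, with the free involution that swaps the factors. The equivariant acyclic carrier theorem gives an augmentation-preserving chain map
\[
\delta:C_*(\Sigma_k)\to C_*(\Sigma_k)\otimes C_*(\Sigma_k)
\]
that is carried by $c\mapsto C_*(c)\otimes C_*(-c)$ and intertwines the antipodal map with the swap. Because $R_\sigma\cap R_{-\sigma}=\emptyset$, the composite $(\phi\otimes\phi)\delta$ is an equivariant, augmentation-preserving chain map $C_*(\Sigma_k)\to C_*(T)$.

Let $\omega$ denote the characteristic class of a free involution, in the first cohomology of the quotient. The powers of $\omega$ are pulled back from the standard free resolution of $\mathbb Z/2$, so chain maps of the above kind respect them. Embed $S$ in $\bR^\kappa$. The map $(x,y)\mapsto(x-y)/|x-y|$ sends $T$ equivariantly to the $(\kappa-1)$-sphere. Hence $\omega^\kappa=0$ for $T$, and therefore for every $\Sigma_k$.

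The open star neighbourhoods of $\Sigma_0,\dots,\Sigma_b$ cover the sphere, and they retract equivariantly by deformation onto these complexes. By the cup product, $\omega^{\kappa(b+1)}=0$ in $\bR P^{d-1}$. Since $\omega^{d-1}\ne0$ there, $d\le\kappa(b+1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB99} M.~T. Barlow and R.~F. Bass, \emph{Brownian motion and harmonic analysis on Sierpinski carpets}, Canad. J. Math. 51 (1999), 673--744.

\bibitem{B80} G. Besson, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre des surfaces riemanniennes}, Ann. Inst. Fourier 30 (1980), 109--128.

\bibitem{BK26} A. Brolin and P. Kurasov, \emph{Planarity criteria for metric graphs}, arXiv:2601.04050.

\bibitem{CF12} Z.-Q. Chen and M. Fukushima, \emph{Symmetric Markov Processes, Time Change, and Boundary Theory}, Princeton University Press, 2012.

\bibitem{C76} S.-Y. Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. 51 (1976), 43--55.

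\bibitem{C34} S. Claytor, \emph{Topological immersion of Peanian continua in a spherical surface}, Ann. of Math. 35 (1934), 809--835.

\bibitem{CdV86} Y. Colin de Verdi\`ere, \emph{Sur la multiplicit\'e de la premi\`ere valeur propre non nulle du laplacien}, Comment. Math. Helv. 61 (1986), 254--270.

\bibitem{CdV90} Y. Colin de Verdi\`ere, \emph{Sur un nouvel invariant des graphes et un crit\`ere de planarit\'e}, J. Combin. Theory Ser. B 50 (1990), 11--21.

\bibitem{D86} R.~J. Daverman, \emph{Decompositions of Manifolds}, Academic Press, 1986.

\bibitem{Fu71} B. Fuglede, \emph{Connexion en topologie fine et balayage des mesures}, Ann. Inst. Fourier 21 (1971), no.~3, 227--244.

\bibitem{F71} M. Fukushima, \emph{Regular representations of Dirichlet spaces}, Trans. Amer. Math. Soc. 155 (1971), 455--473.

\bibitem{FOT11} M. Fukushima, Y. Oshima and M. Takeda, \emph{Dirichlet Forms and Symmetric Markov Processes}, 2nd ed., de Gruyter, 2011.

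\bibitem{vdH95} H. van der Holst, \emph{A short proof of the planarity characterization of Colin de Verdi\`ere}, J. Combin. Theory Ser. B 65 (1995), 269--272.

\bibitem{IM74} K. It\^o and H.~P. McKean, \emph{Diffusion Processes and Their Sample Paths}, Springer, 1974.

\bibitem{K14} G. Kokarev, \emph{On multiplicity bounds for Schr\"odinger eigenvalues on Riemannian surfaces}, Anal. PDE 7 (2014), 1397--1420.

\bibitem{Ku68} K. Kuratowski, \emph{Topology}, Vol.~II, Academic Press, 1968.

\bibitem{L23} L. Li, \emph{Dirichlet form approach to diffusions with discontinuous scale}, arXiv:2303.07574.

\bibitem{LS98} L. Lov\'asz and A. Schrijver, \emph{A Borsuk theorem for antipodal links and a spectral characterization of linklessly embeddable graphs}, Proc. Amer. Math. Soc. 126 (1998), 1275--1285.

\bibitem{MT01} B. Mohar and C. Thomassen, \emph{Graphs on Surfaces}, Johns Hopkins University Press, 2001.

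\bibitem{N87} N.~S. Nadirashvili, \emph{Multiple eigenvalues of the Laplace operator}, Math. USSR-Sb. 61 (1988), 225--238.

\bibitem{Na92} S.~B. Nadler, Jr., \emph{Continuum Theory: An Introduction}, Marcel Dekker, 1992.

\bibitem{RT02} R.~B. Richter and C. Thomassen, \emph{3-connected planar spaces uniquely embed in the sphere}, Trans. Amer. Math. Soc. 354 (2002), 4585--4595.

\bibitem{S02} B. S\'evennec, \emph{Multiplicity of the second Schr\"odinger eigenvalue on closed surfaces}, Math. Ann. 324 (2002), 195--211.

\bibitem{T05} C. Thomassen, \emph{Classification of locally 2-connected compact metric spaces}, Combinatorica 25 (2005), 85--103.

\end{thebibliography}

\end{document}
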